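\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\E}{\mathbb{E}}

\title{Ascending Auctions with Item Prices\\ for Complement-Free Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study auctions that sell $m$ items by posting one price per item, observing what each bidder demands, and raising some of the prices. Such auctions find an efficient allocation when items are gross substitutes. For general valuations, Blumrosen and Nisan showed that they can guarantee only a vanishing fraction of the optimal welfare. We determine, up to constant factors, what they can guarantee for subadditive and for XOS valuations.

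The answer depends on randomization. The best approximation ratio of a deterministic auction is $\Theta(\log\log m)$ for both classes. The lower bound holds for any finite number of rounds, even if bidders report all of their demanded bundles. In contrast, randomizing only the final allocation secures $1/8$ of the optimal welfare for all subadditive bidders. Both of our auctions use polynomially many rounds. We also show that exact efficiency is impossible for two submodular bidders, even with randomization and personalized prices.
\end{abstract}

\section{Introduction}

Ascending auctions are a standard way to sell many related items, such as spectrum licenses. The seller announces \emph{prices}, each bidder names the bundle that she \emph{demands}, and prices rise until the seller is ready to choose an \emph{allocation}. In its most transparent form, the format has three features:
\begin{enumerate}
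\item The price of a bundle is the sum of the prices of its items.
\item All bidders face the same prices.
\item No price ever falls.
\end{enumerate}
The third feature limits what the seller can learn. Once an item has become expensive, she can no longer ask what a bidder would do if it were cheap. This is harmless for gross substitutes valuations \citep{KC82,GS00}. For general valuations, \citet{BN10} prove that no ascending auction with item prices is efficient, and that none guarantees a constant fraction of the optimal welfare.

These results leave open the large territory in between, where items are neither gross substitutes nor complements. We ask two questions about it:
\begin{enumerate}
\item Does the absence of complements allow an ascending auction to find an efficient allocation?
\item If not, what fraction of the optimal welfare can an ascending auction guarantee?
\end{enumerate}
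A market with four items answers the first question negatively. For the second, we give asymptotically tight bounds for subadditive and XOS valuations, both with and without randomization.

\subsection{Our Results}

In Section~\ref{sec:model}, we define ascending auctions following \citet{BN10}. Bidders report their demand truthfully. The seller may raise prices by any rule, and may choose the allocation as any function of the reports.

In Section~\ref{sec:limits}, we establish two limits of this format. First, no ascending auction is efficient for submodular bidders, even if it randomizes and quotes different prices to different bidders (Proposition~\ref{prop:exact}). Second, every deterministic ascending auction loses a factor of $\Omega(\log\log m)$ for XOS bidders (Theorem~\ref{thm:lower}). The reason is that rising prices cannot detect complements. Until she drops out, a bidder with strong complementarities behaves exactly like many different XOS bidders. These XOS bidders disagree about which items of a demanded bundle carry its value, and a deterministic seller must commit to a guess.

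In Section~\ref{sec:auctions}, we give matching auctions for all subadditive bidders. One is deterministic and is an $O(\log\log m)$-approximation (Theorem~\ref{thm:det}). The other sets prices deterministically, randomizes the final allocation, and obtains $1/8$ of the optimal welfare in expectation (Theorem~\ref{thm:rand}). Table~\ref{tab:results} summarizes the bounds. To our knowledge, no constant guarantee and no superconstant lower bound was known for either class in this model.

\begin{table}[h]
\centering
\begin{tabular}{lcc}
\toprule
 & Deterministic & Randomized\\
\midrule
XOS & $\Theta(\log\log m)$ & $\Theta(1)$\\
Subadditive & $\Theta(\log\log m)$ & $\Theta(1)$\\
\bottomrule
\end{tabular}
\caption{Optimal approximation ratios of ascending auctions with anonymous item prices.}
\label{tab:results}
\end{table}

The main difficulty for the positive results is that bidders abandon items whose prices they have driven up. We sell such items to bidders who demanded them \emph{before} the increase. Subadditivity justifies this: if a bidder's utility falls by almost as much as the price of her old bundle rises, then every part of that bundle is worth almost its new price.

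\subsection{Related Work}

The closest work is that of \citet{BN10}, who introduce the informational view of ascending auctions that we adopt. Our four-item example adapts their argument in which learning one hidden value destroys the chance to learn another. Communication lower bounds \citep{NS06} and the hardness of finding envy-free prices for submodular bidders \citep{BZN23} constrain auctions with limited resources. Our impossibility results place no limit on computation or on the finite number of rounds.

A second line of work analyzes particular formats. \citet{FKL12} obtain half of the optimal welfare for submodular bidders, and \citet{BCV15} extend this to valuations whose marginal values can grow by only a bounded factor. That factor is unbounded for XOS valuations. These auctions also hold bidders to their standing bids, which elicits information that demand at ascending prices does not (see the remark in Section~\ref{sec:model}). \citet{BCHV16} show that a combinatorial clock auction with $n$ bidders is an $O(C^2\log n\log^2 m)$-approximation when demanded bundles have at most $C$ items. Like them, we account separately for prices and for remaining utility. We need no bound on bundle sizes.

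Constant approximations are known with more powerful queries. \citet{DNS10} give one for XOS bidders who also reveal additive clauses. \citet{Fei09} gives one for subadditive bidders by rounding the configuration linear program, which is solved with demand queries at unrestricted prices. We use his rounding theorem in our randomized auction.

Several of our tools have earlier sources. The sum of utilities and prices is the potential function of \citet{Aus06}, who also recovers changes in utility from demand along a price path. Our price increments use multiplicative weights in the manner of \citet{GK07}. The repeated squaring of item loads in our deterministic auction is an idea of \citet{DKL20}, who use it to compute posted prices from known value distributions. They also prove an $\Omega(\log\log m)$ barrier for their technique, whereas Theorem~\ref{thm:lower} concerns all deterministic ascending auctions. The set system in our lower bound is of a kind familiar from set-cover integrality gaps and from pathological submeasures \citep{HC75}.

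\section{Model}\label{sec:model}

There are $n$ bidders and a set $M$ of $m\ge 2$ items. Bidder $i$ has a monotone \emph{valuation} $v_i:2^M\to\mathbb{R}_{\ge0}$ with $v_i(\emptyset)=0$. For a vector $p\in\mathbb{R}^M$, write $p(S)=\sum_{j\in S}p(j)$. Vectors are compared coordinatewise. A valuation $v$ is
\begin{itemize}
\item \emph{submodular} if $v(S\cup T)+v(S\cap T)\le v(S)+v(T)$ for all $S,T$;
\item \emph{XOS} if $v(S)=\max_a a(S)$ over a finite set of nonnegative vectors $a$, called \emph{clauses};
\item \emph{subadditive}, or \emph{complement-free}, if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$.
\end{itemize}
Each class is contained in the next. An \emph{allocation} is a list of disjoint bundles $(A_1,\dots,A_n)$. Its \emph{welfare} is $\sum_i v_i(A_i)$, and $\OPT$ is the largest welfare of any allocation.

\paragraph{Demand.} At prices $p\ge0$, bidder $i$ has \emph{utility} $u_i(p)=\max_S\{v_i(S)-p(S)\}$ and \emph{demands} every bundle that attains the maximum. Thus
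\begin{equation}\label{eq:basic}
v_i(S)\le u_i(p)+p(S)\qquad\text{for all }S\subseteq M.
\end{equation}
Let $U(p)=\sum_i u_i(p)$. Summing \eqref{eq:basic} over an optimal allocation gives
\begin{equation}\label{eq:dual}
\OPT\le U(p)+p(M).
\end{equation}

\paragraph{Auctions.} The seller knows $n$, $m$, and a number $H$ such that $1\le\OPT\le H$. This fixes a unit of money. She knows the class of the valuations and nothing else about them.

\begin{definition}[Ascending auction]\label{def:auction}
A \emph{deterministic ascending auction} is a finite decision tree with the following properties.
\begin{itemize}
\item Each internal node is a \emph{round}, labeled with a price vector $p\ge0$. Every bidder reports a bundle that she demands at $p$, and the node has a child for each possible list of reports.
\item The price vectors are nondecreasing along every path from the root.
\item Each leaf is labeled with an allocation.
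\end{itemize}
A \emph{randomized} ascending auction is a distribution over deterministic ones. An auction is a \emph{$\rho$-approximation} for a class if its expected welfare is at least $\OPT/\rho$ for every profile in the class with $1\le\OPT\le H$, however the bidders break ties.
\end{definition}

The prices in this definition are \emph{anonymous}. With \emph{personalized} prices, each bidder instead faces her own nondecreasing sequence of price vectors.

In the impossibility results, we let every bidder report \emph{all} of her demanded bundles. This only helps the seller, who can then break ties on the bidders' behalf.

\begin{remark}
Some formats commit a bidder to the items on which she is the standing high bidder, and ask only what she would add to them. This amounts to a demand query in which the prices of her own items have fallen to zero. Such queries are not ascending in the sense of Definition~\ref{def:auction}.
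\end{remark}

The following market shows how a price increase can hide information permanently.

\begin{example}\label{ex:four}
There are two bidders and four items, split into pairs $A=\{a_1,a_2\}$ and $B=\{b_1,b_2\}$. The valuations are as follows, where $\alpha,\beta\in\{14,15,16\}$.
\begin{center}
\begin{tabular}{cccccc}
\toprule
 & One item & $A$ & $B$ & Any other pair & Three or four items\\
\midrule
$v_1$ & $12$ & $\alpha$ & $\beta$ & $20$ & $22$\\
$v_2$ & $12$ & $24$ & $24$ & $18$ & $24$\\
\bottomrule
\end{tabular}
\end{center}
Both valuations are submodular. Indeed, consider adding $a_1$ to the bundles $\emptyset$, $\{a_2\}$, $\{b_1\}$, $\{a_2,b_1\}$, $B$ and $B\cup\{a_2\}$. The marginal values are $12,\ \alpha-12,\ 8,\ 2,\ 22-\beta,\ 0$ for bidder~1, and $12,\ 12,\ 6,\ 6,\ 0,\ 0$ for bidder~2. They weakly decrease under inclusion, and the other cases are symmetric.

If bidder~1 demands $A$, she gains neither by dropping an item nor by adding one. So the items of $A$ cost at most $4$ each, and the items of $B$ cost at least $6$ each. Call such prices \emph{$A$-revealing}, and define \emph{$B$-revealing} prices symmetrically. A nondecreasing sequence cannot contain prices of both kinds.
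\end{example}

\section{Limits of Ascending Prices}\label{sec:limits}

We rule out exact efficiency in Section~\ref{sec:exact}, and deterministic constant approximations in Section~\ref{sec:lower}. One technical proof is deferred to Appendix~\ref{app:limits}.

\subsection{Exact Efficiency}\label{sec:exact}

\begin{proposition}\label{prop:exact}
Let $H\ge40$. For two submodular bidders and four items, no ascending auction guarantees more than $159/160$ of the optimal welfare, even with randomization and personalized prices.
\end{proposition}

\begin{proof}
In Example~\ref{ex:four}, the allocation $(A,B)$ has welfare $\alpha+24$, the allocation $(B,A)$ has welfare $\beta+24$, and every other allocation has welfare at most $38$.

Run a deterministic auction on $(\alpha,\beta)=(15,15)$. By symmetry, assume that bidder~1 never faces $B$-revealing prices. Then $B$ is not demanded in any round for any of the three values of $\beta$, so her reports do not depend on $\beta$. The auction therefore chooses the same allocation on $(15,14)$ and $(15,16)$, and it loses at least one unit of welfare on one of them.

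Hence every deterministic auction loses at least $1/4$ on average over the profiles $(15,14)$, $(15,16)$, $(14,15)$ and $(16,15)$. A randomized auction then loses at least $1/4$ in expectation on one of these profiles, and each of them has $\OPT\le40$.
\end{proof}

\subsection{Auctions without Randomization}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $K\ge3$ be an integer, let $\log_2\log_2 m\ge2K$, and let $n=K^3$ and $H\ge2n$. For every deterministic ascending auction, there is a profile of XOS valuations with $1\le \OPT\le H$ on which the welfare is at most $(48/K)\,\OPT$.
\end{theorem}

Taking $K=\lfloor\frac12\log_2\log_2m\rfloor$ gives a lower bound of $\Omega(\log\log m)$. The theorem follows from two lemmas. We first run the auction on identical \emph{decoy} bidders, whose valuation has complements. Lemma~\ref{lem:little} shows that their reports certify little welfare for any allocation. Lemma~\ref{lem:imitate} replaces the decoys by XOS bidders whose values for the allocated bundles are barely more than what was certified.

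\paragraph{The decoy.} Let $h=2^K$ and $\Lambda=\{1,\dots,nh\}$. Label each item with an $h$-element subset of $\Lambda$, using every such subset at least once. This is possible because $\binom{nh}{h}\le(en)^h\le 2^{2^{2K}}\le m$. For $\sigma\subseteq\Lambda$, let $C_\sigma$ be the set of items whose label contains $\sigma$. It is nonempty whenever $|\sigma|\le h$. Define
\[
v_0(S)=\max\Big\{1-\frac kK \;:\; k\in\{0,\dots,K\},\ \ S\supseteq C_\sigma\text{ for some }\sigma\text{ with }|\sigma|\le2^k\Big\},
\]
with $v_0(S)=0$ if no $k$ qualifies. Then $v_0$ is monotone, $v_0(\emptyset)=0$, and $v_0(C_{\{r\}})=1$ for every $r\in\Lambda$. Since $C_\sigma\cap C_{\sigma'}=C_{\sigma\cup\sigma'}$, we also have
\begin{equation}\label{eq:intersect}
v_0(S\cap S')\ge\min\{v_0(S),v_0(S')\}-1/K\qquad\text{for all }S,S'.
\end{equation}

Fix a deterministic auction. The decoy valuation is $v(S)=v_0(S)+z(S)$, where $z$ is a strictly positive vector with $z(M)<1/K$. We choose $z$ so that $v$ has a unique demanded bundle at every price vector in the auction's tree. This excludes only finitely many hyperplanes.

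Run the auction with $n$ decoys. Let $\tau$ be the number of rounds before the first round with empty demand, or the total number of rounds if demand is never empty. For $t\le\tau$, let $p_t$ be the prices in round $t$ and let $D_t$ be the demanded bundle. If there is a round $\tau+1$, let $p_{\tau+1}$ be its prices. Otherwise, let $p_{\tau+1}$ be any vector that dominates all posted prices and has every coordinate at least $2$. Write $\mu_t$ for the decoy's utility at $p_t$. In both cases $\mu_{\tau+1}=0$.

\paragraph{Certified value.} For $T\subseteq M$, define
\[
\Gamma(T)=\max\big\{v(D_t)-\mu_s-p_s(D_t\setminus T)\;:\;1\le t\le\tau,\ \ t\le s\le\tau+1\big\},
\]
with $\Gamma(T)=0$ if $\tau=0$. Taking $s=t$ shows that $\Gamma(T)\ge0$. By \eqref{eq:basic}, a subadditive bidder with the decoy's demands and utilities must value $T$ at no less than $\Gamma(T)$.

\begin{lemma}\label{lem:little}
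Every allocation $(A_1,\dots,A_n)$ satisfies $\sum_i\Gamma(A_i)\le5K^2$.
\end{lemma}

\begin{proof}
Assume $\tau\ge1$. For each bidder $i$, let $t_i\le s_i$ attain $\Gamma(A_i)$, and put $L_i=D_{t_i}\setminus A_i$. Group the bidders by the pair $\big(v_0(D_{t_i}),\lfloor K\mu_{s_i}\rfloor\big)$. Since $0\le\mu_{s_i}<1+1/K$, there are at most $(K+1)^2$ groups.

Fix a group $I$. Let $\nu$ be its common value of $v_0(D_{t_i})$, let $s=\min_{i\in I}s_i$, and put $\theta=\nu-1/K-\mu_s\le1$. For $i\in I$ we have $v(D_{t_i})\le\nu+1/K$, $\mu_{s_i}\ge\mu_s-1/K$ and $p_{s_i}\ge p_s$. Therefore
\begin{equation}\label{eq:group}
\Gamma(A_i)\le\theta+3/K-p_s(L_i).
\end{equation}
For distinct $i,i'\in I$, inequalities \eqref{eq:basic} and \eqref{eq:intersect} give $p_s(D_{t_i}\cap D_{t_{i'}})\ge\theta$. Let $N_j$ be the number of $i\in I$ with $j\in D_{t_i}$. Item $j$ is allocated at most once, so it lies in at least $N_j-1$ of the sets $L_i$ with $i\in I$. Summing over ordered pairs of distinct members of $I$,
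\[
|I|(|I|-1)\,\theta\le\sum_j p_s(j)\,N_j(N_j-1)\le|I|\sum_{i\in I}p_s(L_i).
\]
Together with \eqref{eq:group}, this gives $\sum_{i\in I}\Gamma(A_i)\le\theta+3|I|/K\le1+3|I|/K$. The total over all groups is at most $(K+1)^2+3n/K\le5K^2$.
\end{proof}

\begin{lemma}\label{lem:imitate}
There are XOS valuations $v^T$, one for each $T\subseteq M$, with the following properties.
\begin{enumerate}
\item[(i)] All profiles of the form $(v^{T_1},\dots,v^{T_n})$ lead the auction to the same leaf.
\item[(ii)] $v^T(T)\le\Gamma(T)+3/K$ for every $T$.
\item[(iii)] If $T_1,\dots,T_n$ are disjoint, the profile $(v^{T_1},\dots,v^{T_n})$ has $n/6\le\OPT\le2n$.
\end{enumerate}
\end{lemma}

The valuation $v^T$ has one clause for each reported bundle $D_t$, which places almost as little weight on $T$ as the later prices permit. It also has a hidden clause inside each set $C_{\{r\}}$. The hidden clauses never affect the reports. They make the optimal welfare large, because each item lies in only a $1/n$ fraction of the sets $C_{\{r\}}$. The full proof is in Appendix~\ref{app:limits}.

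\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $(A_1,\dots,A_n)$ be the allocation at the leaf of Lemma~\ref{lem:imitate}(i), and give bidder $i$ the valuation $v^{A_i}$. The auction chooses this allocation. By Lemma~\ref{lem:little} and Lemma~\ref{lem:imitate}(ii), its welfare is at most $5K^2+3n/K=8K^2$. By Lemma~\ref{lem:imitate}(iii), $K^3/6\le\OPT\le2n$.
\end{proof}

\section{Auctions for Subadditive Bidders}\label{sec:auctions}

We now turn to positive results, and assume throughout that all valuations are subadditive. Section~\ref{sec:prices} describes a price process that both auctions share. Section~\ref{sec:drops} shows how to convert its reports into welfare. Sections~\ref{sec:rand} and~\ref{sec:det} then give the two auctions. Two routine proofs are deferred to Appendix~\ref{app:auctions}.

\subsection{Raising Prices}\label{sec:prices}

A \emph{sample} $x=(x_1,\dots,x_n)$ assigns to each bidder a distribution over bundles. Its \emph{load} is
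\[
\max_{j\in M}\ \sum_i\Pr_{D\sim x_i}[j\in D].
\]
The process runs in stages. Stage $k$ ends with prices $p^k$ and with a sample $x^k$ of recently demanded bundles whose load is at most a target $\lambda_k$. Until then, it looks for price increases that lower total utility at a rate close to $\lambda_k$.

Let $k^*$ be the least nonnegative integer with $(3/2)^{k^*}\ge n$, so that $k^*\le 2n$. Define
\[
\lambda_0=(3/2)^{k^*},\qquad \lambda_k=\tfrac23\,\lambda_{k-1}\min\{1,\lambda_{k-1}\},\qquad c_k=\tfrac9{10}\,\lambda_k .
\]
Then $\lambda_{k^*+r}=(2/3)^{2^r-1}$ for $r\ge0$. Let $J$ be the least $r\ge1$ with $\lambda_{k^*+r}\le1/(2m)$. We have
\[
J\le\log_2\log_2m+4\le2m.
\]
Stages $1,\dots,k^*$ are \emph{early}, and stages $k^*+1,\dots,k^*+J$ are \emph{late}. Note that
\begin{equation}\label{eq:rates}
c_k=\tfrac35\lambda_{k-1}\ \text{ in an early stage},\qquad c_k=\tfrac35\lambda_{k-1}^2\ \text{ in a late stage}.
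\end{equation}

Stage $0$ is a single round at prices $p^0=0$, and $x_i^0$ is the point mass on bidder $i$'s report. From then on, the seller keeps a base price vector $p$, initially zero. She also keeps a \emph{credit} $d_i^k$ for each bidder and stage, initially zero. Credits are bookkeeping and involve no payment. Let $G$ denote the current sum of all credits. Stage $k\ge1$ repeats the following \emph{probe} until one probe fails.

\begin{enumerate}
\item Set $w(j)=\delta$ for every item $j$, where $\delta=(n+G)/(4000\,n^2m^{12})$.
\item Repeat the following at most $R_k=\lceil500\,n\ln m/c_k\rceil$ times.
\begin{enumerate}
\item Post the prices $p+w$ and collect the reports $D_1,\dots,D_n$.
\item If $\sum_i w(D_i)\ge c_k\,w(M)$, the probe \emph{succeeds}. Add $w(D_i)$ to $d_i^k$ for each $i$, replace $p$ by $p+w$, and end the probe.
\item Otherwise, multiply each $w(j)$ by $1+\ell_j/(50n)$, where $\ell_j=|\{i:j\in D_i\}|$.
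\end{enumerate}
\item If all $R_k$ rounds pass without success, the probe \emph{fails}. Replace $p$ by $p+w$ and set $p^k=p$. Let $x_i^k$ be the empirical distribution of bidder $i$'s $R_k$ reports in this probe.
\end{enumerate}

The posted prices never fall. Write $\Delta^k=p^k-p^{k-1}$ and $d^k=\sum_i d_i^k$. All errors in the analysis are measured in units of
\[
\omega=\frac{\OPT}{1000\,nm}.
\]

\begin{lemma}\label{lem:stages}
The process completes stages $0,\dots,k^*+J$ in a number of rounds that is polynomial in $n$, $m$ and $\log H$. It satisfies (a) and (b) for $k\ge1$, and (c) and (d) for $k\ge0$:
\begin{enumerate}
\item[(a)] $d_i^k\le u_i(p^{k-1})-u_i(p^k)$ for every bidder $i$.
\item[(b)] $d^k\ge c_k\big(\Delta^k(M)-\omega\big)$.
\item[(c)] The load of $x^k$ is at most $\lambda_k$.
\item[(d)] Every $D$ in the support of $x_i^k$ has $v_i(D)\ge u_i(p^k)+p^k(D)-\omega$.
\end{enumerate}
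\end{lemma}

A successful probe proves that total utility fell by at least $c_k$ times the price increase. A failed probe raises prices by at most $\omega$ in total, and the multiplicative update forces its reports to be spread over the items. To obtain a finite tree, we stop at the round bound of the lemma even if the reports are inconsistent.

\subsection{The Role of Falling Utility}\label{sec:drops}

The next lemma bounds the value of \emph{every} part of a bundle that was demanded before a price increase. The bidder need not demand any of its items afterward.

\begin{lemma}\label{lem:certificate}
Let $k\ge1$, let $D$ be in the support of $x_i^{k-1}$, and let $T\subseteq D$. Then
\[
v_i(T)\ge p^k(T)+d_i^k-\Delta^k(D)-\omega.
\]
\end{lemma}

\begin{proof}
By subadditivity, Lemma~\ref{lem:stages}(d), and \eqref{eq:basic} at prices $p^k$,
\[
v_i(T)\ge v_i(D)-v_i(D\setminus T)\ge u_i(p^{k-1})+p^{k-1}(D)-\omega-u_i(p^k)-p^k(D\setminus T).
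\]
Now apply Lemma~\ref{lem:stages}(a) and the identity $p^{k-1}(D)-p^k(D\setminus T)=p^k(T)-\Delta^k(D)$.
\end{proof}

This suggests a family of allocation rules. Fix numbers $\pi_k\ge0$, for $k\ge1$, whose sum is at most one. Independently, each bidder $i$ is assigned a stage $k_i$, equal to $k$ with probability $\pi_k$. With the remaining probability she is inactive. For an active bidder we draw $D_i\sim x_i^{k_i-1}$, and say that she \emph{requests} the items of $D_i$. Each requested item goes to a requester with the latest stage, with ties broken by index.

Let $N_j^k$ be the number of bidders who have stage $k$ and request item $j$. The \emph{score} of an outcome is
\[
\Phi=\sum_{i\text{ active}}d_i^{k_i}-\sum_{k,j}\Delta^k(j)\binom{N_j^k}{2}.
\]
The seller can compute the score from the reports.

\begin{lemma}\label{lem:score}
Every outcome has welfare at least $\Phi-n\omega$. Moreover,
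\[
\E[\Phi]\ge\sum_k\Big(\pi_k\,d^k-\tfrac12(\pi_k\lambda_{k-1})^2\,\Delta^k(M)\Big).
\]
\end{lemma}

\begin{proof}
Let $A_i\subseteq D_i$ be the bundle of an active bidder $i$. If $N_j^k\ge1$, then item $j$ goes to a bidder whose stage is at least $k$. Since $p^{k_i}=\sum_{k\le k_i}\Delta^k$, summing over active bidders gives
\[
\sum_i p^{k_i}(A_i)\ge\sum_{k,j}\Delta^k(j)\min\{N_j^k,1\},\qquad\text{while}\qquad \sum_i\Delta^{k_i}(D_i)=\sum_{k,j}\Delta^k(j)\,N_j^k.
\]
The first claim now follows from Lemma~\ref{lem:certificate} and the inequality $N-\min\{N,1\}\le\binom N2$.

For the second claim, $N_j^k$ is a sum of independent indicators, and its mean is at most $\pi_k\lambda_{k-1}$ by Lemma~\ref{lem:stages}(c). Hence $\E\binom{N_j^k}{2}\le\frac12(\pi_k\lambda_{k-1})^2$.
\end{proof}

We use two kinds of rules. Let $P=p^{k^*}(M)$ be the total price after the early stages.

\paragraph{The early rule.} Set $\pi_k=1/(2\lambda_{k-1})$ for every early stage, and $\pi_k=0$ otherwise. These numbers sum to at most $\frac12\sum_{r\ge1}(2/3)^r=1$. By Lemma~\ref{lem:stages}(b) and \eqref{eq:rates}, each early stage has $\pi_kd^k\ge\frac3{10}(\Delta^k(M)-\omega)$. So
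\begin{equation}\label{eq:early}
\E[\Phi]\ge\Big(\frac3{10}-\frac18\Big)P-\frac3{10}k^*\omega\ge\frac7{40}P-n\omega.
\end{equation}

\paragraph{The late rules.} For a single late stage $k$, set $\pi_k=1$. Lemma~\ref{lem:stages}(b) gives $\Delta^k(M)\le d^k/c_k+\omega$. By \eqref{eq:rates} and $\lambda_{k-1}\le1$,
\begin{equation}\label{eq:late}
\E[\Phi]\ge d^k-\frac56d^k-\frac\omega2\ge\frac16d^k-n\omega.
\end{equation}

\subsection{A Randomized Auction}\label{sec:rand}

By \eqref{eq:dual}, $\OPT\le P+U(p^{k^*})$. The early rule recovers a constant fraction of the first term. For the second term, we use the following result.

\begin{theorem}[\citealp{Fei09}]\label{thm:feige}
There is a randomized procedure that receives only a sample $x$ of load at most one, and returns an allocation whose expected welfare is at least $\frac12\sum_i\E_{D\sim x_i}[v_i(D)]$ for every profile of subadditive valuations.
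\end{theorem}

The procedure has no access to the valuations, so it requires no further rounds.

\begin{theorem}\label{thm:rand}
There is a randomized ascending auction that is an $8$-approximation for subadditive bidders. Its prices are deterministic, and its number of rounds is polynomial in $n$, $m$ and $\log H$.
\end{theorem}

\begin{proof}
Run stages $0,\dots,k^*$. With probability $20/27$, allocate by the early rule. By Lemma~\ref{lem:score} and \eqref{eq:early}, this yields expected welfare at least $\frac7{40}P-2n\omega$.

With probability $7/27$, apply Theorem~\ref{thm:feige} to $x^{k^*}$, whose load is at most $\lambda_{k^*}=1$. By Lemma~\ref{lem:stages}(d), this yields expected welfare at least $\frac12\big(U(p^{k^*})-n\omega\big)$. Overall, the expected welfare is at least
\[
\frac7{54}\big(P+U(p^{k^*})\big)-2n\omega\ge\Big(\frac7{54}-\frac1{1000}\Big)\OPT\ge\frac18\,\OPT.\qedhere
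\]
\end{proof}

\subsection{A Deterministic Auction}\label{sec:det}

The seller cannot tell which outcomes of Theorem~\ref{thm:feige} are good. A deterministic auction therefore continues through the late stages, which convert the remaining utility into scores that she can observe. Credits may underestimate the fall in utility, so we first make them more accurate.

\begin{lemma}\label{lem:accurate}
By inserting polynomially many rounds, while keeping prices nondecreasing, the seller can replace the late-stage credits by weakly larger numbers such that Lemma~\ref{lem:stages} still holds and every late stage $k$ satisfies
\[
U(p^{k-1})-U(p^k)\le2d^k+\omega.
\]
\end{lemma}

The proof divides each price increase into small equal steps and adds up the cost of each step to the bundle demanded after it. Section~\ref{sec:drops} used only the conclusions of Lemma~\ref{lem:stages}, so its results apply to the new credits.

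\begin{theorem}\label{thm:det}
There is a deterministic ascending auction that is a $50(\log_2\log_2m+4)$-approximation for subadditive bidders. Its number of rounds is polynomial in $n$, $m$ and $\log H$.
\end{theorem}

\begin{proof}
Run all stages, with the credits of Lemma~\ref{lem:accurate}. For the early rule and for each of the $J$ late rules, select an outcome whose score is at least the expected score of that rule. The method of conditional expectations finds one without further queries, because $\Phi$ is a sum of known terms that each involve at most two bidders. Among these $J+1$ outcomes, output one with the largest score $\Phi^*$.

Let $Z=\Phi^*+n\omega$. By \eqref{eq:early} and \eqref{eq:late}, we have $Z\ge0$, $P\le6Z$, and $d^k\le6Z$ for every late stage $k$.

Next, we bound the utility that remains after the last stage $f=k^*+J$. Subadditivity gives $v_i(D)\le|D|\cdot\OPT$. By Lemma~\ref{lem:stages}(c) and (d),
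\[
U(p^f)\le\sum_i\E_{D\sim x_i^f}[v_i(D)]+n\omega\le m\lambda_f\,\OPT+n\omega\le\tfrac12\OPT+n\omega.
\]
Combining this with \eqref{eq:dual} and Lemma~\ref{lem:accurate},
\[
\OPT\le P+U(p^{k^*})\le6Z+J(12Z+\omega)+\tfrac12\OPT+n\omega.
\]
Since $J\le2m$, we have $(J+n)\omega\le0.003\,\OPT$. Hence $18JZ\ge0.497\,\OPT$, and $Z\ge\OPT/(37J)$. By Lemma~\ref{lem:score}, the welfare is at least
\[
Z-2n\omega\ge\frac{\OPT}{37J}-\frac{\OPT}{250J}\ge\frac{\OPT}{50J}.\qedhere
\]
\end{proof}

XOS valuations are subadditive, so Theorems~\ref{thm:lower}, \ref{thm:rand} and~\ref{thm:det} give all entries of Table~\ref{tab:results}.

\section{Discussion}

Without complements, a single sequence of rising item prices reveals enough to secure a constant fraction of the optimal welfare. It does so in a limited sense: the reports identify a good lottery, but need not identify any good allocation. Insisting on one allocation costs a factor of $\Theta(\log\log m)$. The results leave several directions open:
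\begin{itemize}
\item Both of our auctions apply to submodular bidders, but the hard valuations of Theorem~\ref{thm:lower} are only XOS. Is there a deterministic constant approximation for submodular bidders?
\item Lemma~\ref{lem:little} uses the fact that all bidders face the same prices. Do personalized prices allow a deterministic constant approximation for subadditive bidders?
\item Our hard valuations are real-valued and depend on the auction's price increments. Does the lower bound persist if all values lie on a grid that the seller knows?
\item We did not optimize the constant $8$ or the number of rounds, which is a polynomial of high degree. What is the best constant, and can a practical increment rule approach it?
\item We assume truthful reports, since our subject is the information that prices reveal. Which guarantees survive strategic bidding?
\end{itemize}

\appendix

\section{Omitted Proofs from Section~\ref{sec:limits}}\label{app:limits}

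Along a nondecreasing sequence of prices, the minimum of the upper bounds \eqref{eq:basic} is a submodular function. The next lemma records the consequence that we need. It combines an observation on minima of submodular functions \citep{Lov83} with the greedy construction of \citet{Edm70}.

\begin{lemma}\label{lem:envelope}
Let $0\le q_1\le\dots\le q_r$ be vectors, and let $\gamma_1,\dots,\gamma_r\ge0$ be numbers with $\gamma_r=0$. Define $g(S)=\min_s\{\gamma_s+q_s(S)\}$. For any $L\subseteq D\subseteq M$, there is a vector $b\ge0$ supported on $D$ such that $b(L)=g(L)$, $b(D)=g(D)$, and $b(S)\le g(S)$ for all $S$.
\end{lemma}

\begin{proof}
The function $g$ is monotone and $g(\emptyset)=0$. Suppose that $g(S)$ is attained at index $s$ and $g(S')$ at index $t$, where $s\le t$ without loss of generality. Then
\begin{align*}
g(S\cup S')+g(S\cap S')&\le\gamma_s+q_s(S\cup S')+\gamma_t+q_t(S\cap S')\\
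&=g(S)+g(S')-(q_t-q_s)(S'\setminus S)\le g(S)+g(S').
\end{align*}
So $g$ is submodular. Order $D$ with the items of $L$ first, and let $b(j)$ be the marginal value of $j$ under $g$ given its predecessors. The two equalities follow by telescoping. For $j\in S\cap D$, submodularity bounds $b(j)$ by the marginal value of $j$ given its predecessors in $S$. Hence $b(S)\le g(S\cap D)\le g(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:imitate}]
We construct two kinds of clauses and then verify the three properties.

\paragraph{Clauses for reported bundles.} Fix $t\le\tau$ and $T\subseteq M$. Apply Lemma~\ref{lem:envelope} with $D=D_t$, $L=D_t\setminus T$, and
\[
g(S)=\min_{t\le s\le\tau+1}\{\mu_s+(p_s-p_t)(S)\}.
\]
Here $g(D_t)=\mu_t$. Indeed, the term $s=t$ equals $\mu_t$, and by \eqref{eq:basic} every term is at least $v(D_t)-p_t(D_t)=\mu_t$. Let $a^{t,T}$ equal $p_t+b$ on $D_t$ and zero elsewhere. Then $a=a^{t,T}$ satisfies
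\begin{gather}
a\text{ is supported on }D_t,\qquad a\ge p_t\text{ on }D_t,\qquad a(D_t)=v(D_t),\label{eq:clause1}\\
a(S)\le\mu_s+p_s(S)\quad\text{for all }S\text{ and all }t\le s\le\tau+1.\label{eq:clause2}
\end{gather}
Moreover, $a^{t,T}(T)=v(D_t)-p_t(L)-g(L)\le\Gamma(T)$.

To make ties independent of $T$, we mix in the average over all bundles:
\[
\bar a^{t,T}=\Big(1-\frac1K\Big)a^{t,T}+\frac1{K\,2^m}\sum_{T'\subseteq M}a^{t,T'}.
\]
This vector also satisfies \eqref{eq:clause1} and \eqref{eq:clause2}. Since $v(D_t)\le2$, we have $\bar a^{t,T}(T)\le\Gamma(T)+2/K$. By \eqref{eq:clause2} with $s=\tau+1$, every $a^{t,T'}$ is at most $p_{\tau+1}$. Every $T'$ has positive weight in the mixture, so for each $t$ and each item $j$,
\begin{equation}\label{eq:dichotomy}
\text{either }\ \bar a^{t,T}(j)=p_{\tau+1}(j)\ \text{ for all }T,\qquad\text{or }\ \bar a^{t,T}(j)<p_{\tau+1}(j)\ \text{ for all }T.
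\end{equation}

Choose $\varepsilon>0$ so that $\varepsilon\tau$ is smaller than each of the following finitely many positive numbers:
\begin{itemize}
\item $1/K$;
\item every positive difference $p_{\tau+1}(j)-\bar a^{t,T}(j)$;
\item every gap $\mu_s-\big(v(S)-p_s(S)\big)$ with $s\le\tau$ and $S\ne D_s$.
\end{itemize}
The gaps are positive because the decoy's demand is unique. \emph{Clause $t$} of $v^T$ is obtained from $\bar a^{t,T}$ by adding $\varepsilon t/|D_t|$ to each item of the nonempty set $D_t$. Its total weight is $v(D_t)+\varepsilon t$.

\paragraph{Hidden clauses.} Fix $r\in\Lambda$. Apply Lemma~\ref{lem:envelope} with $L=D=C_{\{r\}}$ and $g(S)=\min_{1\le s\le\tau+1}\{\mu_s+p_s(S)\}$. By \eqref{eq:basic}, $g(C_{\{r\}})\ge v(C_{\{r\}})\ge1$. Scaling the resulting vector down gives a vector $y^r\ge0$, supported on $C_{\{r\}}$, with
\begin{equation}\label{eq:hidden}
y^r(M)=\tfrac12,\qquad y^r(S)\le\tfrac12\big(\mu_s+p_s(S)\big)\quad\text{for all }S\text{ and all }s\le\tau+1.
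\end{equation}
\emph{Hidden clause $r$} of $v^T$ equals $y^r$ outside $T$ and zero on $T$. Let $v^T$ be the maximum of clauses $1,\dots,\tau$ and all hidden clauses.

\paragraph{Property (i).} The \emph{surplus} of a clause $a$ at prices $q$ is $\sum_j\max\{a(j)-q(j),0\}$. An XOS bidder demands $S$ exactly when, for some clause $a$ of largest surplus, $S$ contains every item with $a(j)>q(j)$ and no item with $a(j)<q(j)$.

First consider the prices $p_s$ for some $s\le\tau$.
\begin{itemize}
\item A hidden clause has surplus at most $\mu_s$, by \eqref{eq:hidden}.
\item A clause $t<s$ has surplus at most $\mu_s+\varepsilon t<\mu_s+\varepsilon s$, by \eqref{eq:clause2}.
\item A clause $t\ge s$ strictly exceeds $p_s$ on $D_t$, by \eqref{eq:clause1} and $p_t\ge p_s$. Its surplus is therefore $v(D_t)-p_s(D_t)+\varepsilon t$. If $D_t\ne D_s$, this is less than $\mu_s$ by the choice of $\varepsilon$. If $D_t=D_s$, it is at least $\mu_s+\varepsilon s$.
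\end{itemize}
So every clause of largest surplus is supported on $D_s$ and strictly exceeds the prices there. Items outside $D_s$ have positive prices, because the decoy valuation is strictly increasing. Hence $v^T$ demands $D_s$ and nothing else, just as the decoy does. Every profile $(v^{T_1},\dots,v^{T_n})$ thus follows the decoys' path for the first $\tau$ rounds.

If this path has reached a leaf, we are done. Otherwise, all remaining prices satisfy $q\ge p_{\tau+1}$. We claim that each coordinate $j$ of each clause is either the same for all $T$, or strictly below $p_{\tau+1}(j)$ for all $T$. For clause $t$, this follows from \eqref{eq:dichotomy} and the choice of $\varepsilon$. For a hidden clause, \eqref{eq:hidden} gives $y^r(j)\le\frac12p_{\tau+1}(j)$. So the coordinate is zero for all $T$ if $p_{\tau+1}(j)=0$, and is strictly below $p_{\tau+1}(j)$ otherwise.

By the claim, neither the surplus of a clause at $q$ nor its comparison with $q$ in any coordinate depends on $T$. All valuations $v^T$ therefore have the same demanded bundles at $q$, and all profiles reach the same leaf.

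\paragraph{Property (ii).} Hidden clauses vanish on $T$. Clause $t$ gives $T$ a weight of at most $\bar a^{t,T}(T)+\varepsilon t\le\Gamma(T)+3/K$.

\paragraph{Property (iii).} Every clause has total weight at most $1+2/K\le2$, so $\OPT\le2n$.

For the lower bound, draw $r_1,\dots,r_n\in\Lambda$ independently and uniformly. Give bidder $i$ the items of $C_{\{r_i\}}$ that lie in no other bidder's set. A fixed item lies in a random $C_{\{r\}}$ with probability $h/(nh)=1/n$. So, given $r_i$, bidder $i$ keeps each item of $C_{\{r_i\}}$ with probability $(1-1/n)^{n-1}\ge1/e$. Evaluating her bundle with hidden clause $r_i$, the expected welfare is at least
\[
\frac1e\,\E_r\Big[\sum_i y^r(M\setminus T_i)\Big]\ge\frac{n-1}{2e}\ge\frac n6 .
\]
The first inequality uses $y^r(M)=\frac12$ and the disjointness of the $T_i$. The second uses $n\ge27$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:auctions}}\label{app:auctions}

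\begin{proof}[Proof of Lemma~\ref{lem:stages}]
\emph{Part (a).} Suppose that a probe succeeds at prices $p+w$, with report $D_i$. Then
\[
u_i(p)\ge v_i(D_i)-p(D_i)=u_i(p+w)+w(D_i).
\]
So each credit is at most the corresponding fall in utility. Utilities never rise, and (a) follows by summing over the stage. The same argument shows that $G\le U(0)\le n\,\OPT$ at all times. Since $\OPT\ge1$, we always have
\begin{equation}\label{eq:G}
n+G\le2n\,\OPT.
\end{equation}

\emph{Part (b).} Let $\eta=1/(50n)$. A round without success increases $w(M)$ by
\[
\eta\sum_j\ell_j\,w(j)=\eta\sum_i w(D_i)<\eta c_k\,w(M).
\]
The minimality of $k^*$ gives $c_k\le n$ for $k\ge1$. So the definition of $R_k$ implies $10\ln m\le\eta c_kR_k\le10\ln m+1/50$. At the end of a failed probe, therefore,
\begin{equation}\label{eq:waste}
w(M)\le m\delta\,e^{\eta c_kR_k}\le2m^{11}\delta\le\omega,
\end{equation}
where the last step uses \eqref{eq:G}. The vector $\Delta^k$ is the sum of the increments of the successful probes and of one failed probe. The successful probes thus raise the total price by at least $\Delta^k(M)-\omega$. Each earns total credit at least $c_k$ times its price increase, which proves (b).

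\emph{Part (c).} The load of $x^0$ is at most $n\le\lambda_0$. For $k\ge1$, let $\bar\ell_j$ be the average of $\ell_j$ over the failed probe, so that the load of $x^k$ is $\max_j\bar\ell_j$. Since $\eta\ell_j\le1/50$, we have $\ln(1+\eta\ell_j)\ge0.99\,\eta\ell_j$. At the end of the probe,
\[
\delta\,e^{0.99\,\eta R_k\bar\ell_j}\le w(j)\le m\delta\,e^{\eta c_kR_k}\le\delta\,e^{1.1\,\eta c_kR_k}.
\]
Hence $\bar\ell_j\le\frac{10}9c_k=\lambda_k$.

\emph{Part (d).} The case $k=0$ is immediate. For $k\ge1$, the bundle $D$ was demanded during the failed probe, at prices $q\le p^k$ with $(p^k-q)(M)\le\omega$ by \eqref{eq:waste}. So $v_i(D)=u_i(q)+q(D)\ge u_i(p^k)+p^k(D)-\omega$.

\emph{Number of rounds.} By the minimality of $J$, every stage has $\lambda_k\ge1/(6m^2)$, and hence $c_k\ge1/(7m^2)$. Each probe therefore takes $O(nm^2\log m)$ rounds. There are $k^*+J\le2n+2m$ failed probes. A successful probe increases $G$ by at least $c_km\delta$, so it multiplies $n+G$ by at least $1+1/(28000\,n^2m^{13})$. The quantity $n+G$ starts at $n$ and never exceeds $2nH$, by \eqref{eq:G}. There are thus $O(n^2m^{13}\log(2H))$ successful probes.
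\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:accurate}]
Fix a late stage $k$, and let $Q=\lceil n/c_k\rceil=O(nm^2)$. Consider the nondecreasing sequence formed by $p^{k-1}$, the vectors posted in stage $k$, and $p^k$. Each term is known to the seller before she moves to it. Between consecutive terms $q\le q'$, she inserts rounds at the prices
\[
q_t=q+\frac tQ(q'-q),\qquad t=1,\dots,Q.
\]
The reports in these rounds do not affect the probes, which continue to use the original credits.

Fix a bidder $i$. Let $S_t$ be her report at $q_t$ for $t\ge1$, and let $S_0$ be any bundle that she demands at $q_0=q$. Put $e_t=(q'-q)(S_t)/Q$. Comparing each of the bundles $S_{t-1}$ and $S_t$ at the two price vectors $q_{t-1}$ and $q_t$ gives
\[
e_t\le u_i(q_{t-1})-u_i(q_t)\le e_{t-1}.
\]
Summing over $t$, and using $e_Q\ge0$ and $e_0\le(q'-q)(M)/Q$,
\[
\sum_{t=1}^Q e_t\le u_i(q)-u_i(q')\le\sum_{t=1}^Q e_t+\frac{(q'-q)(M)}Q.
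\]
The seller observes $e_1,\dots,e_Q$. Adding these sums over the stage, she obtains a lower bound on $u_i(p^{k-1})-u_i(p^k)$ whose error is at most $\Delta^k(M)/Q$.

After the last round, replace $d_i^k$ by the larger of this bound and the original credit. Parts (a) and (b) of Lemma~\ref{lem:stages} remain true, and parts (c) and (d) are unaffected. Finally, by part (b) and $c_k\le1$,
\[
U(p^{k-1})-U(p^k)\le d^k+\frac nQ\,\Delta^k(M)\le d^k+c_k\,\Delta^k(M)\le2d^k+\omega.\qedhere
\]
\end{proof}

\end{document}
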